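\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Cr}{C^{*}_{\mathrm{red}}}
\newcommand{\fr}{*_{\mathrm{red}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title{On Free Absorption and the First $\ell^{2}$-Betti Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Shlyakhtenko's semicircular absorption theorem from free groups to groups that are not free products. If a finitely generated nonamenable ICC group $G$ has a non-inner $\ell^2$-cocycle with finite fifth moment, then $L(G)\cong L(G)*L(\F_\infty)$. Under a rank condition, satisfied by hyperbolic surface groups, $\Cr(G)$ also absorbs every countable free semicircular system. Such cocycles force $\beta_1^{(2)}(G)>0$, but this is not necessary for absorption: we construct finitely generated groups $G$ with fixed price one and no nonzero $\ell^2$-Betti number for which $L(G)\cong L(\F_2)$. Thus the vanishing of the first $\ell^2$-Betti number is not an invariant of the group von Neumann algebra.
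\end{abstract}
\maketitle

\section{Introduction.}

The free group factors $L(\F_n)$, $2\le n\le\infty$, were recently shown to be mutually isomorphic \cite{OAI}. Shlyakhtenko \cite[Theorem 4.1 and Corollary 4.2]{Sh26} found a $C^*$-algebraic form of this result. Write $Q_J$ for the $C^*$-algebra of a free semicircular family indexed by a nonempty, at most countable set $J$. Then
\[
\Cr(\F_n)\cong \Cr(\F_n)\fr Q_J .
\]
He extended this to free products of two algebras containing Haar unitaries. Infinite free products had been treated by Hirshberg and Phillips \cite{HP}. Elliott, Li and Niu \cite{ELN} have since given further absorption criteria, together with a classification theorem. The absorbing algebras in these papers all come from free product constructions.

The arguments of \cite{OAI,Sh26} are driven by a cocycle into the regular representation. This suggests that for an ICC group $G$ one might have
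\begin{equation}\label{eq:guess}
L(G)\cong L(G)*L(\F_\infty)\quad\Longleftrightarrow\quad\beta_1^{(2)}(G)>0 .
\end{equation}
We prove the implication $\Leftarrow$ under a moment condition, and we disprove the implication $\Rightarrow$.

Let $G$ be finitely generated, with word length $|\cdot|$. Call a cocycle $c:G\to\ell^2(G;\R)$ \emph{decaying} if
\[
\sum_{h\in G}|h|^5\,c(g)(h)^2<\infty\qquad(g\in G).
\]
It is enough to check this for $g$ in a generating set. Our results are as follows; in the first two, $G$ is nonamenable and ICC.
\begin{itemize}
\item If $G$ has a decaying cocycle that is not inner, then $L(G)\cong L(G)*L(\F_J)$ (Theorem \ref{thm:abs}). This covers all torsion-free non-elementary convex cocompact Kleinian groups of infinite covolume.
\item If, for some $a,b\in G$, the values $(c(a),c(b))$ of the decaying cocycles are dense in $\ell^2(G;\R)^2$, then $\Cr(G)\cong\Cr(G)\fr Q_J$ (Theorem \ref{thm:abs}). This covers the free groups, and also $\pi_1(\Sigma)$ for every closed surface $\Sigma$ with $\chi(\Sigma)<0$.
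\item There are continuum many finitely generated sofic groups $G$ with
\[
L(G)\cong L(\F_2),\qquad \beta_n^{(2)}(G)=0\quad\text{for all }n\geq 0,
\]
and with fixed price $1$ (Theorem \ref{thm:example}).
\end{itemize}

The last result answers a question recorded as open in \cite[\S1]{Sh26}: an isomorphism $L(G)\cong L(G')$ does not force $\beta_1^{(2)}(G)$ and $\beta_1^{(2)}(G')$ to vanish simultaneously. All positive values of $\beta_1^{(2)}$ were already known to occur among groups with factor $L(\F_2)$, by \cite{PS} and \cite{OAI}. On the other hand, a finitely presented sofic group with $\beta_1^{(2)}=0$ has a strongly $1$-bounded von Neumann algebra \cite{Sh21}, and so cannot absorb $L(\F_\infty)$ \cite{Jung}. Our examples show that finite presentation cannot be weakened to finite generation in that theorem.

Orientable surface group factors are free group factors by \cite{ShF}; for these groups it is the $C^*$-statement that is new. We do not know whether $\Leftarrow$ in \eqref{eq:guess} holds without a moment condition, or whether one non-inner decaying cocycle suffices for $C^*$-absorption.

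\subsection{The approximation properties}\label{sec:aap}

Following \cite{Sh26}, an inclusion $N\subset M$ of separable tracial von Neumann algebras has \emph{AAP} if the following holds. For every finite $F\subset N$, $z\in M$ and $\epsilon>0$, there are $y\in N$ and a trace-preserving automorphism $\alpha$ of $M$ with
\[
\|\alpha(x)-x\|_2<\epsilon\quad(x\in F),\qquad\|\alpha(y)-z\|_2<\epsilon .
\]
The same condition in operator norm, for separable unital $C^*$-algebras with a trace, is \emph{CAAP}. We use two facts about both properties.
\begin{enumerate}
\item The property holds if and only if the inclusion is a pointwise limit of surjective trace-preserving isomorphisms $N\to M$ \cite[Propositions 1.1 and 1.2]{Sh26}.
\item If every $N_n\subset N_{n+1}$ has the property, then so does the inclusion of $N_0$ in the closure of $\bigcup_nN_n$ \cite[Proposition 1.11]{Sh26}.
\end{enumerate}

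\subsection{Outline of the proof}

The basic mechanism comes from \cite{OAI}: a cocycle can be small on the generators and of order one on a long word, so that its flow moves that word while barely moving the generators.

Flows of algebraic derivations were constructed in \cite{Voi02,Sh09}; see \cite{DI} for related free dilations. On a one-ended group, every finitely supported cocycle is inner, so we need flows of infinitely supported ones. We obtain them in \S\ref{sec:flows} from a commutator estimate on Fock space. The long words are found in \S\ref{sec:words}.

Absorption is proved in \S\ref{sec:abs}. When $\beta_1^{(2)}$ is small, a long word can be moved in only a small proportion of all directions. We therefore absorb a circular element one row at a time. Examples are given in \S\ref{sec:examples}.

In \S\ref{sec:example} we show that certain quotient maps of groups, which lower $\beta_1^{(2)}$, are approximated by isomorphisms of the group factors. Iterating drives $\beta_1^{(2)}$ to zero and leaves the factor unchanged.

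\section{Exponentiating cocycles to flows}\label{sec:flows}

We identify $\ell^2(G)$ with $L^2(L(G))$, and $\delta_g$ with $u_g$. Cocycles satisfy $c(gh)=c(g)+g\,c(h)$ and are real valued unless stated otherwise. They form a right $\R G$-module under $(cx)(g)=c(g)x$, and the decaying ones form a submodule. We write $c_k\to0$ for pointwise convergence. All automorphisms preserve the trace.

For a finite subgroup $B<G$ put
\[
G[B]=\langle G,z\mid zb=bz\ \ (b\in B)\rangle .
\]
Let $H$ be a selfadjoint generator of $W^*(u_z)$ with $\tau(H)=0$. The elements $H_h=u_hHu_h^*$, $hB\in G/B$, are free, and $L(G[B])$ is the crossed product by $G$ of the algebra they generate. For $v\in\ell^2(G/B)$ let $H(v)=\sum_{hB}v(hB)H_h$. Voiculescu's inequality for sums of free variables \cite{Voi86} gives
\begin{equation}\label{eq:norm}
\|H(v)\|\le3\|H\|\,\|v\|_2 .
\end{equation}
The $*$-algebra $C_0$ generated by $G$ and $H$ is the algebraic free product of $\C G$ and $\C B\otimes\C[H]$ over $\C B$. Let $C$ be its norm closure. A cocycle $c:G\to\ell^2(G/B;\R)$ that vanishes on $B$ therefore defines a $*$-derivation $D:C_0\to C$ by
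\begin{equation}\label{eq:D}
Du_g=iH(c(g))u_g,\qquad DH=0 .
\end{equation}

\begin{lem}\label{lem:trace}
We have $\tau\circ D=0$.
\end{lem}
\begin{proof}
Let $a_j$ be a polynomial in $H_{h_j}$ for $1\le j\le k$, and put $h_0=e$, $h_{k+1}=g$. The Leibniz rule gives
\begin{equation}\label{eq:leibniz}
D(a_1\cdots a_ku_g)=i\sum_{j=0}^ka_1\cdots a_j\,H\bigl(c(h_{j+1})-c(h_j)\bigr)\,a_{j+1}\cdots a_ku_g .
\end{equation}
To compute the trace we may assume that $g=e$, that the $a_j$ are centered, and that $h_jB\ne h_{j+1}B$ for $1\le j<k$. By freeness, an inserted $H_h$ contributes only if it has the same index as a neighbouring $a_m$. So the trace is
\[
i\sum_{m=1}^k\bigl(c(h_{m+1})-c(h_{m-1})\bigr)(h_mB)\ \tau\bigl(a_1\cdots(H_{h_m}a_m)\cdots a_k\bigr).
\]
The $m$-th trace vanishes unless $k=1$, or $1<m<k$ and $h_{m-1}B=h_{m+1}B$. In both cases its coefficient is zero.
\end{proof}

We say that $D$ \emph{generates a flow} if there is a one-parameter group $(\alpha_t)$ of automorphisms of $C$ with $\frac{d}{dt}\alpha_t(x)=\alpha_t(Dx)$ in norm for all $x\in C_0$. The algebraic case is due to Voiculescu \cite{Voi02}; see also \cite[Lemma 2.2]{Sh26}.

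\begin{lem}\label{lem:alg}
Let $C_0$ be a finitely generated dense unital $*$-subalgebra of a $C^*$-algebra $C$ with a faithful tracial state. Every $*$-derivation $D:C_0\to C_0$ with $\tau\circ D=0$ generates a flow.
\end{lem}

Indeed, on the generators the series $\sum t^nD^nx/n!$ converge in norm for small $t$, and they preserve joint moments. For decaying cocycles these series need not be defined.

\begin{prop}\label{prop:flow}
Suppose that $G$ is finitely generated, $B$ is trivial, $H=S$ is standard semicircular, and $c$ is decaying. Then the derivation \eqref{eq:D} generates a flow on $\Cr(G)\fr C^*(S)$.
\end{prop}
\begin{proof}
Constants implicit in $\lesssim$ depend only on $c$ and the word metric $d(x,y)=|x^{-1}y|$.

\emph{An estimate along geodesics.} For $x,y\in G$ put
\[
v=c(y)-c(x),\qquad\eta(h)=1+d(x,h)+d(h,y)-d(x,y).
\]
We claim that
\begin{equation}\label{eq:geo}
\sum_hv(h)^2\eta(h)^4\lesssim d(x,y).
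\end{equation}
Take a geodesic $x=x_0,\dots,x_m=y$, with $x_{j+1}=x_js_j$, so that $v=\sum_{j<m}x_jc(s_j)$. Fix $h$ and let $d_j=1+|x_j^{-1}h|$. Then $\eta(h)\le2\min_jd_j$, and at most $2R$ indices satisfy $d_j\le R$. Hence $\sum_jd_j^{-5}\lesssim\eta(h)^{-4}$. By Cauchy--Schwarz,
\[
v(h)^2\eta(h)^4\lesssim\sum_{j<m}d_j^5\,c(s_j)(x_j^{-1}h)^2 .
\]
Summing over $h$ proves \eqref{eq:geo}.

\emph{The matrix of $D$.} Let $W$ denote the Wick product for the free semicircular family $(u_hSu_h^*)_{h\in G}$. For $\bh=(h_0,\dots,h_{k+1})$ with $h_0=e$ and $k\geq0$, put
\[
W_{\bh}=W(\delta_{h_1}\otimes\cdots\otimes\delta_{h_k})u_{h_{k+1}},\qquad
\cN(\bh)=k+1+\sum_{j=0}^kd(h_j,h_{j+1}).
\]
The $W_\bh$ are a linear basis of $C_0$ and an orthonormal basis of $L^2(C)$. We regard $\cN$ as a diagonal operator. Define
\[
LW_\bh=\sum_{j=0}^k\sum_{h\in G}\bigl(c(h_{j+1})-c(h_j)\bigr)(h)\ W_{(h_0,\dots,h_j,h,h_{j+1},\dots,h_{k+1})}.
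\]
By \eqref{eq:leibniz}, $D$ changes the parity of the degree $k$ and raises it by at most one, with top component $iL$. By Lemma \ref{lem:trace}, $D$ is skew-symmetric. Hence $D=iA$ on $C_0$, where $A=L+L^*$.

Inserting $h$ between $h_j$ and $h_{j+1}$ increases $\cN$ by the number $\eta=\eta(h)\ge1$ attached to $(x,y)=(h_j,h_{j+1})$. Define $T$ like $L$, but with each coefficient $v(h)$ replaced by $|v(h)|\eta^2$. A tuple of degree $k+1$ arises from at most $k+1$ insertions. So Cauchy--Schwarz and \eqref{eq:geo} give, for $\xi=\sum\xi_\bh W_\bh\in C_0$,
\[
\|T\xi\|_2^2\lesssim\sum_\bh|\xi_\bh|^2(k+1)\sum_jd(h_j,h_{j+1})\le\|\cN\xi\|_2^2 .
\]
Thus $T\cN^{-1}$ is bounded, and so is every matrix that it dominates entrywise.

\emph{The flow on the von Neumann algebra.} Since insertions increase $\cN$, the matrices
\[
L\cN^{-1},\qquad\cN^{-1}L,\qquad\cN^{-1/2}[\cN,L]\cN^{-1/2}
\]
are dominated by $T\cN^{-1}$. Therefore, on $C_0$,
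\[
\|A\xi\|_2\lesssim\|\cN\xi\|_2,\qquad|\langle A\xi,\cN\xi\rangle-\langle\cN\xi,A\xi\rangle|\lesssim\|\cN^{1/2}\xi\|_2^2 .
\]
By Nelson's commutator theorem \cite[Theorem X.37]{RS}, $A$ is essentially selfadjoint on $C_0$. Its closure kills the trace vector and satisfies $i[\bar A,x]=Dx$ for $x\in C_0$. Bratteli and Robinson \cite{BR} proved that a selfadjoint operator which kills a cyclic trace vector, and has the domain of the induced derivation as a core, generates automorphisms of the von Neumann algebra. So $\alpha_t=\operatorname{Ad}e^{it\bar A}$ is a group of automorphisms of $W^*(C)$.

For $x\in C_0$ we have $\alpha_t(x)-x=\int_0^t\alpha_s(Dx)\,ds$ weakly. Hence $t\mapsto\alpha_t(x)$ is norm continuous for $x\in C_0$, and by density for $x\in C$. It is therefore norm differentiable for $x\in C_0$.

\emph{Invariance of $C$.} As $\alpha_t(S)=S$, it remains to show that $\alpha_t(u_g)\in C$ for all $t$. Let $\phi=\min(\cN,R)^2$. An insertion at $\bh$ increases $\phi$ by at most $3\eta^2\phi(\bh)/\cN(\bh)$. So $[\phi,L]\phi^{-1}$ and $\phi^{-1}[\phi,L]$ are dominated by $3T\cN^{-1}$, and
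\[
\|[\phi,A]\xi\|_2\lesssim\|\phi\xi\|_2
\]
uniformly in $R$. The bounded operator $\phi$ thus preserves the domain of $\bar A$, and Gronwall's inequality bounds $\|\phi\,\alpha_t(u_g)\|_2$ independently of $R$. Consequently $\alpha_t(u_g)$ lies in the domain of $\cN^2$.

The operator $A$ never changes the last entry of $\bh$. Hence $\alpha_t(u_g)=\sum_kW(\xi_k)u_g$, with $\xi_k\in\ell^2(G)^{\otimes k}$ and $\sum_k(k+1)^4\|\xi_k\|^2<\infty$. By Bo\.zejko's inequality $\|W(\xi_k)\|\le(k+1)\|\xi_k\|$ \cite{Boz}, this series converges in norm, and its terms lie in $C$.
\end{proof}

We shall need sums of such derivations, but we can avoid exponentiating the sums. For the rest of this section and in \S\ref{sec:abs}, let $Z=(S+iS')/\sqrt2$ be a standard circular element free from $L(G)$. Put
\[
C=\Cr(G)\fr C^*(Z),\qquad C_0=*\text{-}\mathrm{Alg}(G,Z).
\]
Call a derivation $D:C_0\to C$ \emph{tangent} if there are automorphisms $\alpha_t$ of $C$ such that
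\[
\alpha_t(x)=x+tDx+o(t)\qquad(x\in C_0)
\]
in norm as $t\to0$. Composing such curves shows that tangent derivations form a real vector space.

For $\rho\in\ell^2(G;\R)$ write $\rho\#X=\sum_h\rho(h)u_hXu_h^*$. If $u,u'\in L(G)$ are unitaries, then $uZu'$ is again a standard circular element free from $L(G)$, and its $G$-conjugates are $*$-free. Hence $\|\rho\#(uZu')\|=2\|\rho\|_2$. By the Russo--Dye theorem and by orthogonality,
\begin{equation}\label{eq:sharp}
\|\rho\#(bZ)\|\le2\|\rho\|_2\|b\|,\qquad\|\rho\#(bZ)\|_2=\|\rho\|_2\|b\|_2\qquad(b\in L(G)).
\end{equation}

Let $Z'=\lambda u_xZu_y$, with $x,y\in G$ and $\lambda\in\C\setminus\{0\}$, and let $c$ be decaying. Define a $*$-derivation $D[c,Z']$ by
\[
u_g\mapsto\bigl(c(g)\#(Z'-Z'^*)\bigr)u_g,\qquad Z'\mapsto0 .
\]
It is tangent: apply Proposition \ref{prop:flow} to the imaginary part of $Z'$, and let the flow fix the real part. Its value at $u_g$ has norm at most $4|\lambda|\,\|c(g)\|_2$.

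\begin{lem}\label{lem:rot}
Let $D$ be tangent, $F\subset C_0$ finite, $y,z\in C_0$ and $\kappa>0$. Let $\|\cdot\|$ be either the operator norm or the $2$-norm. There is an automorphism $\theta$ of $C$ with
\[
\|\theta(x)-x\|\le2\|Dx\|+\kappa\quad(x\in F),\qquad
\|\theta(y)-z\|\le2\bigl(\|Dy-z\|+\|Dz+y\|\bigr)+\kappa .
\]
\end{lem}
\begin{proof}
Put $y_t=y\cos t+z\sin t$ and $h=\pi/2n$. Uniformly in $t$,
\[
\|\alpha_h(y_t)-y_{t+h}\|\le h\bigl(\|Dy-z\|+\|Dz+y\|\bigr)+o(h).
\]
Also $\|\alpha_h(x)-x\|\le h\|Dx\|+o(h)$. Since $\alpha_h$ is isometric, these errors add under iteration. Take $\theta=\alpha_h^n$ with $n$ large.
\end{proof}

\section{Constructing cocycles that detect a long word}\label{sec:words}

Let $N=L(G)$, and let $\mathcal U\supset\ell^2(G)$ be its algebra of affiliated operators. Conjugating Fourier coefficients is an isometric conjugate-linear $*$-automorphism of $N$. Together with Kaplansky's density theorem, this gives the following remark. If $x\in N$ has real coefficients, there are $x_n\in\R G$ with $\|x_n\|\le\|x\|$ and $\xi x_n\to\xi x$ for every $\xi\in\ell^2(G)$.

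\begin{lem}\label{lem:weak}
Suppose that $G$ is finitely generated and nonamenable, and has a non-inner decaying cocycle. There are decaying cocycles $c_k\to0$ and elements $w_k\in G$ such that $\rho_k=c_k(w_k)$ satisfies
\[
\rho_k(e)=1,\qquad\sup_k\|\rho_k\|_2<\infty .
\]
\end{lem}
\begin{proof}
Let $c$ be the given cocycle, and let $\mu$ be uniform on a finite symmetric generating set. By nonamenability, $1-\sum\mu(s)u_s$ is invertible. So there is $\zeta\in\ell^2(G)$ such that $c_0(g)=c(g)+g\zeta-\zeta$ satisfies $\sum\mu(s)c_0(s)=0$. As $c$ is not inner, $c_0\neq0$. Choose a projection $q\in N$ such that the operators $c_0(s)q$, $s\in\operatorname{supp}\mu$, are bounded and not all zero.

Let $g_m$ be the $\mu$-random walk. Then $X_m=c_0(g_m)q$ is an $N$-valued martingale whose increments are uniformly bounded in norm, and $\mathbb E\|X_m\|_2^2=m\sigma^2$ for some $\sigma>0$. Expand $\|X_{m+1}\|_4^4$ in powers of the last increment. The linear terms have mean zero, and the others are $O(1+\|X_m\|_2^2)$. Hence $\mathbb E\|X_m\|_4^4=O(m^2)$.

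Apply the Paley--Zygmund inequality to the expected spectral distribution of $|X_m|^2$. This gives $\vartheta>0$ and, for each $m$, an element $w_m\in G$ with
\[
\tau\bigl(1_{[\sigma\sqrt{m/2},\,\infty)}(|c_0(w_m)q|)\bigr)\ge2\vartheta .
\]
We have $\|c_0(w_m)q-c(w_m)q\|_2\le2\|\zeta\|_2$. Put $R_m=\sigma\sqrt m/3$. By subadditivity of distribution functions and Chebyshev's inequality, the projection $e_m=1_{(R_m,\infty)}(|c(w_m)^*|)$ has trace at least $\vartheta$ for large $m$.

The element $x_m=c(w_m)^*|c(w_m)^*|^{-2}e_m$ has real coefficients, satisfies $\|x_m\|\le1/R_m$, and $c(w_m)x_m=e_m$. Choose $x_m'\in\R G$ with $\|x_m'\|\le1/R_m$ and $\|c(w_m)x_m'-e_m\|_2<\vartheta/2$. The cocycles $c_m=cx_m'/\tau(c(w_m)x_m')$ have the required properties.
\end{proof}

Under a rank hypothesis one can prescribe the value at $w_k$. We start from \cite[Lemma 3.2]{Sh26}, which implies the following. In $\F_2=\langle a,b\rangle$ there are $w_k\ne e$ and $x_k\in\R\F_2$ such that
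\begin{equation}\label{eq:fox}
\|x_k\|_2\to0,\qquad\|R_kx_k-1\|_2\to0,
\end{equation}
where $R_k=\partial w_k/\partial a$ is the Fox derivative. Recall that every cocycle with $c(b)=0$ satisfies $c(w_k)=R_kc(a)$. For a finite subgroup $B$ put $p_B=|B|^{-1}\sum_{g\in B}u_g$.

\begin{lem}\label{lem:strong}
Let $G$ be countable and $B<G$ finite. Suppose that $a,b\in G$ commute with $B$ and freely generate a free group. Let $\mathcal Z$ be a right $\R G$-module of cocycles such that the closure of $\{(c(a),c(b)):c\in\mathcal Z\}$ contains $p_B\ell^2(G;\R)\oplus0$. Then there are $c_k\in\mathcal Z$ and $w_k\in\langle a,b\rangle\setminus\{e\}$ with
\[
c_k\to0,\qquad\|c_k(w_k)-p_B\|_2\to0 .
\]
\end{lem}
\begin{proof}
Fix $\epsilon>0$. The closed complex span of the pairs $(c(a),c(b))$ is the range of a projection $P\in M_2(N)$, and $P\ge p_B\oplus0$. Choose $c^1,\dots,c^n\in\mathcal Z$ so that the matrix $T\in M_{2\times n}(\mathcal U)$ with columns $(c^i(a),c^i(b))$ has range projection $P'$ with $(\operatorname{Tr}\otimes\tau)(P-P')<\epsilon$. Choose $T'\in M_{n\times2}(\mathcal U)$ with $TT'=P'$.

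Let $\mathbf x_k$ be the column $(p_Bx_k,0)$, with $x_k$ as in \eqref{eq:fox}. The right support of $\mathbf x_k-P'\mathbf x_k=(P-P')\mathbf x_k$ has trace less than $\epsilon$, and $T'\mathbf x_k\to0$ in measure. So for large $k$ there are projections $e_k\in N$ with $\tau(e_k)>1-2\epsilon$ such that $\mathbf y_k=T'\mathbf x_ke_k$ satisfies
\[
T\mathbf y_k=\mathbf x_ke_k,\qquad\|\mathbf y_k\|\to0 .
\]
The complex cocycles $\sum_ic^iy_{k,i}$ tend to $0$. Their values at $a$ and $b$ are $p_Bx_ke_k$ and $0$. Their value at $w_k$ is therefore $p_BR_kx_ke_k$, which is within $\sqrt{2\epsilon}+o(1)$ of $p_B$.

Replacing each $y_{k,i}$ by its coefficientwise real part does not increase these errors. Now approximate by elements of $\R G$ as above, let $\epsilon\to0$, and pass to a diagonal sequence.
\end{proof}

\section{Semicircular absorption}\label{sec:abs}

\begin{thm}\label{thm:abs}
Let $G$ be a finitely generated nonamenable ICC group, and let $J$ be nonempty and at most countable.
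\begin{enumerate}
\item If $G$ has a non-inner decaying cocycle, then $L(G)\subset L(G)*L(\F_J)$ has AAP.
\item Suppose that there are $a,b\in G$ for which the pairs $(c(a),c(b))$, with $c$ decaying, are dense in $\ell^2(G;\R)^2$. Then $\Cr(G)\subset\Cr(G)\fr Q_J$ has CAAP.
\end{enumerate}
In each case the two algebras are isomorphic.
\end{thm}

It suffices to treat $|J|=2$. Indeed, write $A=\Cr(G)$ and suppose that $A\subset A\fr Q_2$ has CAAP. Each inclusion $A\fr Q_{2n}\subset A\fr Q_{2n+2}$ is isomorphic to this one, so $A\subset A\fr Q_\infty$ has CAAP by \S\ref{sec:aap}. Let $\Phi:A\to A\fr Q_\infty$ be an isomorphism close to the inclusion. Then
\[
A\xrightarrow{\ \Phi\ }A\fr Q_\infty\cong A\fr Q_\infty\fr Q_J\xrightarrow{\ \Phi^{-1}*\mathrm{id}\ }A\fr Q_J
\]
is also close to the inclusion. The von Neumann algebra case is the same.

\subsection{The von Neumann algebra}

Put $N=L(G)$ and $M=N*W^*(Z)$. Take $c_k,w_k,\rho_k$ from Lemma \ref{lem:weak}, and fix a free ultrafilter $\omega$. Let
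\[
\eta_k=\sum_h\rho_k(h)\,u_h\otimes u_h^*\in L^2(N)\otimes L^2(N).
\]
For a projection $p\in N$ define $\epsilon(p)\geq0$ by
\[
\epsilon(p)^2=\lim_{k\to\omega}\Bigl(\sum_{h\ne e}\rho_k(h)^2\|pu_hp\|_2^2+\|(p\otimes p)\eta_k\|^2+2\tau(p)^2\|\rho_k\|_2^2\Bigr),
\]
where $p\otimes p$ acts by left multiplication on both legs.

\begin{lem}\label{lem:row}
Let $F\subset W^*(N,(1-p)Z)$ be finite and $\kappa>0$. There are $w\in G$ and an automorphism $\alpha$ of $M$ with
\[
\|\alpha(x)-x\|_2<\kappa\quad(x\in F),\qquad\|\alpha(pu_w)-pZ\|_2<3\epsilon(p)+\kappa .
\]
\end{lem}
\begin{proof}
For $b\in N$ put $Y_k(b)=\rho_k\#(bZ-Z^*b^*)$. Since $\rho_k(e)=1$,
\[
pY_k(p)-pZ=\sum_{h\ne e}\rho_k(h)\,pu_hpZu_h^*-\sum_h\rho_k(h)\,pu_hZ^*pu_h^* .
\]
The two sums are orthogonal, and their squared $2$-norms are the first two terms in the definition of $\epsilon(p)^2$. Next,
\[
pZY_k(p)+p=\sum_h\rho_k(h)\,pZu_hpZu_h^*-\sum_h\rho_k(h)\,p\bigl(Zu_hZ^*-\tau(u_h)\bigr)pu_h^* .
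\]
All summands here are mutually orthogonal, and each has squared $2$-norm $\rho_k(h)^2\tau(p)^2$. This gives the third term. Hence
\begin{equation}\label{eq:rowerr}
\lim_{k\to\omega}\bigl(\|pY_k(p)-pZ\|_2+\|pZY_k(p)+p\|_2\bigr)\le\sqrt2\,\epsilon(p).
\end{equation}

Choose a contraction $a=\sum a_xu_x\in\C G$ close to $p$ in $2$-norm. By \eqref{eq:sharp}, replacing $p$ by $a$ changes the left side of \eqref{eq:rowerr} by $O(\|a-p\|_2)$. The derivation
\[
D_k=\sum_{x:\,a_x\neq 0}D[c_k,a_xu_xZ]
\]
is tangent, and $D_ku_{w_k}=Y_k(a)u_{w_k}$. The summand indexed by $x$ kills $u_xZ$ and tends to $0$ on each $u_g$. So $D_k\to0$ pointwise in norm on $C_0$.

For $y=au_{w_k}$ and $z=aZu_{w_k}$ we obtain
\[
D_ky-z=(aY_k(a)-aZ)u_{w_k}+o(1),\qquad D_kz+y=(aZY_k(a)+a)u_{w_k}+o(1).
\]
Choose first $a$, then $k$, and put $w=w_k$. Lemma \ref{lem:rot}, with $2$-norm density of $C_0$, gives an automorphism $\theta$ of $M$ that moves $F$ by less than $\kappa$ and satisfies
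\[
\|\theta(pu_w)-pZu_w\|_2<3\epsilon(p)+\kappa .
\]

The element $(1-p)Z+pZu_w^*$ is $N$-valued circular with the same covariance as $Z$, and together with $N$ it generates $M$. So there is an automorphism $\nu$ that fixes $N$ and $(1-p)Z$ and sends $pZu_w$ to $pZ$. Take $\alpha=\nu\theta$.
\end{proof}

The next lemma is a version of Popa's local quantization argument \cite{Popa}.

\begin{lem}\label{lem:pave}
For every $\epsilon>0$ there are projections $p_1,\dots,p_n\in N$ with $\sum_jp_j=1$ and $\sum_j\epsilon(p_j)^2<\epsilon$.
\end{lem}
\begin{proof}
Let $\mathcal K$ be the Hilbert space ultrapower of $L^2(N)\otimes\ell^2(G)$, with $N$ acting on both sides of the first leg. Put
\[
\xi=\Bigl(\sum_{h\ne e}\rho_k(h)\,u_h\otimes\delta_h\Bigr)_k\in\mathcal K .
\]
The first term of $\epsilon(p)^2$ is $\|p\xi p\|^2$. Also $\|x\xi\|=\|\xi x\|=\|x\|_2\|\xi\|$ for $x\in N$.

Because $G$ is nonamenable and ICC and has an unbounded cocycle into $\ell^2(G)$, the factor $N$ does not have property Gamma \cite{Pet}. Hence $\mathcal U(N)$ acts by conjugation on $L^2(N)\ominus\C$ with spectral gap \cite[Theorem 2.1]{Con}. It follows that the central vectors of $\mathcal K$ form the ultrapower of $1\otimes\ell^2(G)$. In particular, $\xi$ is orthogonal to them.

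For a unital matrix subalgebra $A\subset N$, let $E_A$ be the projection of $\mathcal K$ onto the $A$-central vectors. Suppose that $\xi'=E_A\xi\ne0$. Consider the closed convex hull of $\{u\xi'u^*:u\in\mathcal U(A'\cap N)\}$. Its element of least norm is $N$-central, and hence is zero. So some such $u$ satisfies $\|u\xi'u^*-\xi'\|>\|\xi'\|$. The vector $u\xi'u^*$ depends $2$-norm continuously on $u$, so we may take $u$ in a unital matrix subalgebra $A_1\subset A'\cap N$. Then $\xi''=E_{A\vee A_1}\xi$ commutes with $u$, which gives $2\|\xi'-\xi''\|>\|\xi'\|$. Thus $\|\xi''\|^2<\frac34\|\xi'\|^2$.

Iterating, and then enlarging $A$, we find $A\cong M_n(\C)$ with $\|E_A\xi\|^2<\epsilon/2$ and $n$ arbitrarily large. Let $p_1,\dots,p_n$ be the diagonal projections of $A$ in a Haar random orthonormal basis. By Schur's lemma,
\[
\mathbb E\sum_j\|p_j\xi p_j\|^2=\|E_A\xi\|^2+\frac{\|\xi-E_A\xi\|^2}{n+1},\qquad
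\mathbb E\sum_jp_j\otimes p_j=\frac{1+\mathrm{flip}}{n+1}.
\]
Since $\sum_j\tau(p_j)^2=1/n$, the expectation of $\sum_j\epsilon(p_j)^2$ is at most $\epsilon/2+5\sup_k\|\rho_k\|_2^2/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abs}(1)]
Let $F\subset N$ be finite, and take $p_1,\dots,p_n$ from Lemma \ref{lem:pave}. Fix $\kappa>0$. Using Lemma \ref{lem:row}, choose successively automorphisms $\alpha_j$ and contractions $y_j\in p_jN$ with
\[
\|\alpha_j(y_j)-p_jZ\|_2<3\epsilon(p_j)+\kappa .
\]
We also require that $\alpha_j$ move by less than $\kappa$ the elements of $F$, all the $p_i$, the $p_iZ$ with $i\ne j$, and the $y_i$ with $i<j$.

Then $\alpha=\alpha_1\cdots\alpha_n$ moves $F$ by less than $n\kappa$, and
\[
\|\alpha(y_j)-p_jZ\|_2\le3\epsilon(p_j)+n\kappa,\qquad\|\alpha(y_j)-p_j\alpha(y_j)\|_2\le n\kappa .
\]
The vectors $p_j(\alpha(y_j)-Z)$ are mutually orthogonal. So for small $\kappa$, the element $y=\sum_jy_j\in N$ satisfies $\|\alpha(y)-Z\|_2<4\sqrt\epsilon$.

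Truncate the real and imaginary parts of $y$ to $[-2,2]$. This preserves the estimate, since Lipschitz functional calculus is Lipschitz for the $2$-norm, and it gives $\|y\|\le4$. Any $z\in M$ is close in $2$-norm to a $*$-polynomial $P(x_1,\dots,x_r,Z)$ with $x_i\in N$. If $F$ contains the $x_i$ and $\epsilon,\kappa$ are small, then $\alpha(P(x_1,\dots,x_r,y))$ is close to $z$. This is AAP.
\end{proof}

\subsection{The $C^*$-algebra}

Here we transplant a flow from the algebra of one Haar unitary. Let $u$ be a Haar unitary free from $Z$, and put $A=C^*(u,Z)$ and $A_0=*\text{-}\mathrm{Alg}(u,Z)$. Lemmas 2.2, 2.3 and 3.3 of \cite{Sh26} give the following. For every $\epsilon>0$ there are $\xi\in\C[u,u^{-1}]$ and a $*$-derivation $D^\circ:A_0\to A_0$ with $\tau\circ D^\circ=0$ such that
\begin{equation}\label{eq:model}
D^\circ u\in\operatorname{span}\{u^rSu^s\},\qquad D^\circ S=-\xi,\qquad D^\circ S'=0,\qquad\|D^\circ\xi-S\|<\epsilon .
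\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:abs}(2)]
The elements $a,b$ freely generate a free group, by an argument as in \cite{PT}. Otherwise a simple cycle in their Cayley graph would give a nonzero pair $(R,R')\in(\mathbb ZG)^2$ with $Rc(a)+R'c(b)=0$ for all cocycles $c$, contradicting density. So Lemma \ref{lem:strong}, with $B$ trivial, gives decaying cocycles $c_k\to0$ and elements $w_k$ of infinite order with $c_k(w_k)\to\delta_e$. Let $\iota_k:A\to C$ be the embedding with $u\mapsto u_{w_k}$ and $Z\mapsto Z$.

Fix $D^\circ$ as in \eqref{eq:model}. The element $(D^\circ u)u^*$ is skew-adjoint, so it is a finite sum $\sum_j(Z_j-Z_j^*)$ with $Z_j=\lambda_ju^{r_j}Zu^{s_j}$ and $\lambda_j\neq0$. Define $*$-derivations $D_j$ of $A_0$ by
\[
D_ju=(Z_j-Z_j^*)u,\qquad D_jZ_j=0 .
\]
These have the form $D[c,Z_j]$ for the group $\mathbb Z$, so $\tau\circ D_j=0$.

The difference $E=D^\circ-\sum_jD_j$ kills $u$. By Lemma \ref{lem:alg}, it generates a flow on $A$ that fixes $u$. Now $W^*(C)$ is the free product of $L(G)$ and $W^*(\iota_k(A))$ with amalgamation over $W^*(u_{w_k})$. So this flow extends by the identity on $L(G)$, and the extension preserves $C$. We obtain a tangent derivation $E_k$ with $E_k|_{\C G}=0$ and $E_k\iota_k=\iota_kE$.

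Put $D_{j,k}=D[c_k,\iota_kZ_j]$. Then
\[
\|D_{j,k}u_g\|\le4|\lambda_j|\,\|c_k(g)\|_2,\qquad
\|D_{j,k}\iota_ku-\iota_kD_ju\|\le4|\lambda_j|\,\|c_k(w_k)-\delta_e\|_2 .
\]
Both $D_{j,k}\iota_k$ and $\iota_kD_j$ kill $Z_j$, and $u,Z_j$ generate $A_0$. By the Leibniz rule, the tangent derivations $\mathcal D_k=E_k+\sum_jD_{j,k}$ therefore satisfy
\[
\|\mathcal D_ku_g\|\to0\quad(g\in G),\qquad\|\mathcal D_k\iota_kx-\iota_kD^\circ x\|\to0\quad(x\in A_0).
\]

Apply Lemma \ref{lem:rot} in operator norm to $y_1=\iota_k\xi\in\C G$ and $z=S$, with $k$ large. We get an automorphism $\theta_1$ with $\|\theta_1(y_1)-S\|<3\epsilon$, which moves $S'$ and a prescribed finite subset of $\C G$ by less than $\epsilon$. Exchanging $S$ and $S'$, we get $\theta_2$ and $y_2\in\C G$ with $\|\theta_2(y_2)-S'\|<3\epsilon$, where $\theta_2$ moves $y_1$ and the prescribed set by less than $\epsilon$.

Then $\theta_1\theta_2$ takes $y_1,y_2$ to within $4\epsilon$ of $S,S'$, and it moves the prescribed set by less than $2\epsilon$. Approximation by polynomials, as in part (1), gives CAAP.
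\end{proof}

\section{Groups with decaying cocycles}\label{sec:examples}

A finite presentation of $G$ with $n$ generators and $m$ relators has a Fox Jacobian $\mathcal J:\ell^2(G)^n\to\ell^2(G)^m$. Its kernel is the space of complex cocycles.

\begin{cor}\label{cor:ex}
Let $G$ be a finitely generated nonamenable ICC group. Then $L(G)\cong L(G)*L(\F_J)$ in each of the following cases.
\begin{enumerate}
\item $G$ has infinitely many ends.
\item $G$ is a convex cocompact group of isometries of a real hyperbolic space, with critical exponent less than $2$.
\item $G$ is finitely presented, $\beta_1^{(2)}(G)>0$, and $\mathcal J$ has closed range.
\end{enumerate}
In case (3), if $G$ is also torsion-free and satisfies the Atiyah conjecture, then $\Cr(G)\cong\Cr(G)\fr Q_J$.
\end{cor}
\begin{proof}
(1) There is an infinite and co-infinite set $X\subset G$ such that every $gX\triangle X$ is finite. Take $c(g)=1_{gX}-1_X$.

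(2) We use the boundary cocycles of \cite{BP}. In the ball model, let $\phi$ be a linear function that is not constant on the limit set. Put
\[
c(g)(h)=\phi(h^{-1}g\cdot0)-\phi(h^{-1}\cdot0).
\]
For fixed $g$ this is $O(e^{-d(0,h\cdot0)})$. The Poincar\'e series converges at some exponent below $2$, and $|h|=O(1+d(0,h\cdot0))$. So $c$ is decaying. If $c$ were inner, then $\phi(h^{-1}\cdot0)$ would be a constant plus an $\ell^2$ function, and $\phi$ would be constant on the limit set.

(3) For small $\kappa>0$, the powers $(1-\kappa\mathcal J^*\mathcal J)^k$ converge exponentially fast in norm to the projection onto $\ker\mathcal J$. Their entries are real and supported in balls of radius $O(k)$. So the columns of that projection are decaying cocycles, and they generate a dense submodule of $\ker\mathcal J$. The inner cocycles form a closed subspace of dimension $1$, whereas $\dim\ker\mathcal J=1+\beta_1^{(2)}(G)>1$. Hence some column is not inner.

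For the last assertion, take a generator $a\ne e$. The map $c\mapsto c(a)$ has dense range, already on inner cocycles. By the dimension count it has a nonzero kernel. So for some generator $b$, the map $c\mapsto(c(a),c(b))$ has rank greater than $1$. This rank is a difference of the dimensions of the kernels of two matrices over $\mathbb ZG$. It is therefore an integer, and equals $2$. Theorem \ref{thm:abs}(2) applies.
\end{proof}

Case (2) includes all cocompact Fuchsian groups. By \cite{Sul}, it also includes the torsion-free non-elementary convex cocompact Kleinian groups of infinite covolume.

\begin{cor}
If $\Sigma$ is a closed surface with $\chi(\Sigma)<0$, then
\[
\Cr(\pi_1\Sigma)\cong\Cr(\pi_1\Sigma)\fr Q_J .
\]
\end{cor}
\begin{proof}
Use the standard presentation, with $n\ge3$ generators and one relator. Each edge of the universal cover lies on two faces. So $\mathcal J\mathcal J^*=2n-\mathcal A$, where $\mathcal A$ is a signed adjacency operator of the $2n$-regular dual graph. That graph is nonamenable, so $\|\mathcal A\|<2n$. Hence $\mathcal J$ is onto, and $\beta_1^{(2)}=n-2>0$. The group is ICC, torsion-free and free-by-cyclic, so it satisfies the Atiyah conjecture \cite{Lin}.
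\end{proof}

\section{A free group factor with vanishing $\ell^2$-Betti numbers}\label{sec:example}

\begin{thm}\label{thm:example}
Every finitely generated amenable group embeds in a finitely generated sofic group $G$ such that $L(G)\cong L(\F_2)$, $G$ has fixed price $1$, and $\beta_n^{(2)}(G)=0$ for all $n$.
\end{thm}

There are continuum many finitely generated amenable groups, and a countable group contains only countably many of them. So the theorem yields continuum many groups $G$. The construction uses splittings over larger and larger finite subgroups of a fixed amenable group, a device familiar from Dunwoody's inaccessible group \cite{Dun}.

Let $\Lambda_0$ be the given group, and put $\Lambda=(\Lambda_0\times D_\infty)\wr\mathbb Z$. This group is finitely generated, amenable and ICC. Let $s_i,t_i$ be the two generating involutions of the $i$-th copy of $D_\infty$, and let
\[
B_i=\langle s_1,\dots,s_i\rangle\cong(\mathbb Z/2)^i\qquad(i\geq 0).
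\]
Call a group \emph{standard} if it has the form $\Lambda[B_{i_1}]\cdots[B_{i_r}]$ with $r\ge1$. It is a multiple HNN extension of $\Lambda$ over finite subgroups.

\begin{lem}\label{lem:hnn}
If $\Gamma$ is standard, then $L(\Gamma)\subset L(\Gamma[B_i])$ has AAP for every $i$.
\end{lem}
\begin{proof}
A standard group is nonamenable, by Britton's lemma. It is ICC, because $\Lambda$ is ICC and elements outside $\Lambda$ have finite centralizer in $\Lambda$. Consider the cocycle that vanishes on $\Lambda$ and sends the $j$-th stable letter to $p_{B_{i_j}}$. It is finitely supported, and it is not inner because $\Lambda$ is infinite. So Theorem \ref{thm:abs}(1) applies to $N=L(\Gamma)$ and to $\bar N=L(\Gamma[B_i])$.

We claim that $N*L(\F_\infty)\cong\bar N*L(\F_\infty)$ by an isomorphism that fixes $N$. This is a familiar computation with operator-valued semicircular systems \cite{Sh99}. Let $d=|B_i|$, and extend the minimal projections of $L(B_i)$ to matrix units $(e_{jl})_{j,l\le d}$ in the factor $N$.

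The algebra $\bar N$ is generated by $N$ and an $N$-semicircular element $S$ with covariance $E_{L(B_i)}$, which commutes with $L(B_i)$. Equivalently, it is generated by $N$ and the $d$ elements $e_{1j}Se_{j1}$. These form an $N$-semicircular system with diagonal covariance $x\mapsto d\,\tau(e_{11}x)e_{11}$. A semicircular element $S'$ free from $\bar N$ contributes $d^2$ more variables with this covariance, namely the normalized real and imaginary parts of the entries $e_{1j}S'e_{l1}$. So both free products are generated by $N$ and a countably infinite $N$-semicircular system with the same covariance. This proves the claim.

Now compose
\[
N\longrightarrow N*L(\F_\infty)\cong\bar N*L(\F_\infty)\longrightarrow\bar N,
\]
where the first map, and the inverse of the last, are isomorphisms close to the inclusions. The composition is an isomorphism close to the inclusion $N\subset\bar N$.
\end{proof}

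\begin{prop}\label{prop:step}
Let $K=\Lambda[B_{i_1}][B_{i_2}]$ with $i_1,i_2\in\{i,i+1\}$. Let $F\subset K[B_i]$ be finite and $\epsilon>0$. There are a surjective homomorphism $\phi:K[B_i]\to K[B_{i+1}]$ that is the identity on $K$, and an isomorphism $\Theta:L(K[B_i])\to L(K[B_{i+1}])$, such that
\[
\|\Theta(u_g)-u_{\phi(g)}\|_2<\epsilon\qquad(g\in F).
\]
\end{prop}
\begin{proof}
Write $B=B_i$, $B'=B_{i+1}$, $s=s_{i+1}$ and $t=t_{i+1}$. Let $z_1,z_2$ be the stable letters of $K$. Let $z$ and $z'$ be the new stable letters of $K[B]$ and of $\Gamma=K[B']$. Put $\widehat\Gamma=\Gamma[B]=K[B][B']$. We may assume that $F$ consists of $z$ and a finite generating set of $K$.

\emph{The long word.} Put $a=z_1tz_2$ and $b=stst^{-1}$. Both commute with $B$, and $b$ has infinite order. By Britton's lemma, $a$ and $b$ freely generate a free group.

Let $\mathcal Z$ be the module of cocycles $\Gamma\to\R\Gamma$ that vanish on $\Lambda$ and on $z'$. For $c\in\mathcal Z$ we have $c(b)=0$, while the values $c(z_j)\in p_{B_{i_j}}\R\Gamma$ can be prescribed arbitrarily. Since
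\[
z_1^{-1}c(a)=z_1^{-1}c(z_1)+t\,c(z_2),
\]
the vector $z_1^{-1}c(a)$ takes every value in $p_{B'}\R\Gamma+tp_{B'}\R\Gamma$. This space is dense in $p_B\ell^2(\Gamma;\R)$. Indeed, a vector of $p_B\ell^2(\Gamma)$ orthogonal to it is negated by both $s$ and $tst^{-1}$. It is then fixed by $b$, and so is zero.

Thus Lemma \ref{lem:strong} applies. Multiply the resulting cocycles on the right by $|B|p_B$. We obtain finitely supported cocycles $c_k:\Gamma\to\R[\Gamma/B]$ that vanish on $\Lambda$ and $z'$, and elements $w_k\in K$ commuting with $B$, such that $c_k\to0$ and $c_k(w_k)\to\delta_B$. The elements $v_k=w_kz'$ commute with $B$, and $c_k(v_k)=c_k(w_k)$.

\emph{The automorphism.} In $L(\widehat\Gamma)$ write $u_z=e^{iH}$, with $H$ uniformly distributed on $[-\pi,\pi]$. By Lemmas \ref{lem:trace} and \ref{lem:alg}, the derivation \eqref{eq:D} associated with $c_k$ generates a flow $\theta_{k,r}$, $r\in\R$, that fixes $H$. It extends to $L(\widehat\Gamma)$, and
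\[
\frac{d}{dr}\bigl(e^{-irH}\theta_{k,r}(u_{v_k})\bigr)=ie^{-irH}\theta_{k,r}\bigl(H(c_k(v_k)-\delta_B)\,u_{v_k}\bigr).
\]
By \eqref{eq:norm},
\[
\|\theta_{k,1}(u_{v_k})-u_{zv_k}\|\to0,\qquad\|\theta_{k,1}(u_g)-u_g\|\to0\quad(g\in\Gamma).
\]
Let $\nu_k$ be induced by the automorphism of $\widehat\Gamma$ that fixes $\Gamma$ and sends $z$ to $zv_k^{-1}$. Then $\alpha_k=\nu_k\theta_{k,1}$ satisfies
\[
\alpha_k(u_{v_k})\to u_z,\qquad\alpha_k(u_g)\to u_g\quad(g\in\Gamma).
\]

\emph{The isomorphism.} Define $\phi$ by $\phi|_K=\mathrm{id}$ and $\phi(z)=v_k$. It is well defined because $v_k$ commutes with $B$, and it is onto because $z'=w_k^{-1}v_k$. Fix $k$ so large that
\[
\|\alpha_k(u_{\phi(g)})-u_g\|_2<\epsilon/3\qquad(g\in F).
\]
Lemma \ref{lem:hnn} gives isomorphisms $\Phi:L(\Gamma)\to L(\widehat\Gamma)$ and $\Psi:L(K[B])\to L(\widehat\Gamma)$ that move the elements $u_{\phi(g)}$ and $u_g$, $g\in F$, respectively, by less than $\epsilon/3$. Take $\Theta=(\alpha_k\Phi)^{-1}\Psi$. Then
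\[
\|\Theta(u_g)-u_{\phi(g)}\|_2=\|\Psi(u_g)-\alpha_k\Phi(u_{\phi(g)})\|_2<\epsilon\qquad(g\in F).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Start with $G_0=\Lambda[B_0][B_0][B_0]=\Lambda*\F_3$. By \cite{Con,Dyk} and \cite{OAI}, the factor $M=L(G_0)$ is isomorphic to $L(\F_4)\cong L(\F_2)$.

Apply Proposition \ref{prop:step} to the three stable letters in cyclic order. This gives surjections $\phi_n:G_n\to G_{n+1}$ that fix $\Lambda$, with $G_{3i}=\Lambda[B_i][B_i][B_i]$, and isomorphisms $\Theta_n:L(G_n)\to L(G_{n+1})$. Let $\pi_n:G_0\to G_n$ be the composite map, and put
\[
V_n(g)=\Theta_0^{-1}\cdots\Theta_{n-1}^{-1}(u_{\pi_n(g)})\in M\qquad(g\in G_0).
\]
Each $V_n$ is a unitary representation of $G_0$ that generates $M$, and $\tau\circ V_n=1_{\ker\pi_n}$. At stage $n$ we may make $V_{n+1}$ as close as we wish to $V_n$, in $2$-norm, on any finite subset of $\C G_0$.

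Fix a $2$-norm dense sequence $(x_j)$ in $M$. Once $V_n$ is known, choose $P_{n,j}\in\C G_0$ for $j\le n$ with $\|x_j-V_n(P_{n,j})\|_2<2^{-n}$. Then choose $V_{n+1}$ within $2^{-n}$ of $V_n$ on a fixed finite generating set and on all $P_{m,j}$ with $j\le m\le n$.

The representations $V_n$ converge pointwise in $2$-norm to a unitary representation $V$, and $\|x_j-V(P_{n,j})\|_2\le3\cdot2^{-n}$ for $n\geq j$. So $V$ generates $M$. Moreover, $\tau\circ V$ is the indicator function of $\bigcup_n\ker\pi_n$. Hence $M\cong L(G)$, where
\[
G=G_0\big/\textstyle\bigcup_n\ker\pi_n=\varinjlim G_n .
\]
The group $G$ is finitely generated and contains $\Lambda$. Each $G_n$ is sofic \cite{ES}, and therefore so is their limit $G$.

For every $i$, the group $G$ is generated by $\Lambda$ and three elements that commute with $B_i$. Consider a free probability measure preserving action of $G$. The orbit relation of the infinite amenable group $\Lambda$ has cost $1$ \cite{Gab00}. To generate the orbit relation of $G$, it suffices to add the restrictions of those three elements to a fundamental domain for $B_i$. So the cost is at most $1+3\cdot2^{-i}$ for every $i$, and $G$ has fixed price $1$. Gaboriau's inequality $\beta_1^{(2)}\le\mathrm{cost}-1$ \cite{Gab02} gives $\beta_1^{(2)}(G)=0$. Also $\beta_0^{(2)}(G)=0$, since $G$ is infinite.

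Finally let $m\ge2$. The edge groups of $G_n$ are finite, so the Mayer--Vietoris sequence shows that
\[
H_m(\Lambda;L(G))\longrightarrow H_m(G_n;L(G))
\]
is an isomorphism. Homology commutes with direct limits of groups, so $H_m(G;L(G))\cong H_m(\Lambda;L(G))$. The dimension of the latter is $\beta_m^{(2)}(\Lambda)$, which is zero because $\Lambda$ is infinite and amenable \cite[Chapter 6]{Luck}.
\end{proof}

\end{document}
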